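\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\oM{\overline{\mathcal{M}}}
\def\M{\mathcal{M}}
\def\oH{\overline{\mathcal{H}}}
\def\oW{\overline{W}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\A{\mathcal{A}}
\def\D{\mathcal{D}}
\def\Car{\mathcal{C}}
\def\s{\mathbf{s}}
\def\Ch{\mathrm{Ch}}
\def\res{\mathrm{res}}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{remark}[mydef]{Remark}
\theoremstyle{plain}
\newtheorem{myth}{Theorem}
\newtheorem{mypr}[mydef]{Proposition}
\newtheorem{mylem}[mydef]{Lemma}
\newtheorem{mycor}[mydef]{Corollary}

\begin{document}

\title{Classes of strata of differentials in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sauvaget proved that the closures of strata of differentials on complex curves have tautological classes. We prove that, over any algebraically closed field, every irreducible component of every stratum has a tautological class in the Chow ring of $\oM_{g,n}$. The class depends on the characteristic $p$. We compute it for all $p$ when the stratum is holomorphic or has a simple pole.

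We also prove that Sauvaget's formula in the space of stable differentials holds as soon as $p$ exceeds the total order of the prescribed zeros, whatever the genus and the poles. This bound is sharp.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Strata over an arbitrary field}

Let $\Bbbk$ be an algebraically closed field of characteristic $p\geq 0$. Let $2g-2+n>0$, and let $\mu=(m_1,\dots,m_n)$ be a vector of integers with sum $2g-2$. The \emph{stratum} $\M_g(\mu)\subset\M_{g,n}$ is the closed substack on which $\omega(-\sum m_ix_i)$ is trivial. It is defined over $\Z$. We call $x_i$ a \emph{zero} if $m_i\geq0$ and a \emph{pole} otherwise. The vector $\mu$ is \emph{holomorphic} if it has no pole, and \emph{meromorphic} otherwise.

A \emph{component} $W$ of a stratum is an irreducible component with its reduced structure, and $\oW$ is its closure in $\oM_{g,n}$. Chow groups have rational coefficients. A class is \emph{tautological} if it is a linear combination of push-forwards, under gluing maps, of monomials in $\psi$, $\kappa$ and $\lambda$ classes. Such an expression defines a class over every field.

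\subsection{Stable differentials}\label{ssec:cone}

Let $Z=(k_1,\dots,k_n)$ be a vector of nonnegative integers with sum $|Z|$, and let $P=(\beta_1,\dots,\beta_m)$ be a vector of positive integers. We recall the cone $\oH_{g,n,P}\to\oM_{g,n+m}$ of stable differentials from \cite[Section 2]{Sau}. A point over $(C,x_1,\dots,x_n,y_1,\dots,y_m)$ consists of a section $\alpha$ of $\omega(\sum\beta_jy_j)$ and, at each pole of order $\beta\geq2$, of an expression
\begin{equation}\label{eq:polar}
\Big[\Big(\frac uz\Big)^{\beta-1}+a_1\Big(\frac uz\Big)^{\beta-2}+\dots+a_{\beta-2}\frac uz\Big]\frac{dz}z
\end{equation}
of the polar part of $\alpha$ modulo simple poles. Here $u$ and $a_k$ have weights $1/(\beta-1)$ and $k/(\beta-1)$, and only the monomials of integral weight are functions on the cone. This construction makes sense over $\Z$. We put $\xi=c_1(\O(1))$ on $\P\oH_{g,n,P}$.

Let $A_{g,Z,P}$ be the locus where $C$ is smooth, all the coordinates $u$ are nonzero, and $\alpha$ has order exactly $k_i$ at $x_i$. The main theorem of \cite{Sau} computes a polynomial $\Theta_{g,Z,P}$ in $\xi$, with tautological coefficients, such that $[\P\overline A_{g,Z,P}]=\Theta_{g,Z,P}$ over $\C$. It follows that the closure of $\M_g(\mu)$ has a tautological class over $\C$. These are Theorems 1 and 3 of \cite{Sau}, and they hold in Chow groups.

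\subsection{Statement of the results}

The proof in \cite{Sau} uses that strata are smooth and that the residue map is a submersion. Both facts fail in characteristic $p$. Strata can be non-reduced, and a differential $f^p\,dz$ has no residues at all. We show that the conclusion in $\oM_{g,n}$ nevertheless holds, for each component separately.

\begin{myth}\label{th:taut}
For every $\Bbbk$, $g$ and $\mu$, and every component $W$ of $\M_g(\mu)$ over $\Bbbk$, the class $[\oW]\in A^*(\oM_{g,n})$ is tautological.
\end{myth}

We say that $\mu$ is \emph{even} if its zeros have even orders, and its poles either have even orders or are $(-1,-1)$. We say that $\mu$ is \emph{hyperelliptic} if its positive entries are $(2a)$ or $(a,a)$, and its negative entries, if any, are $(-2a')$ or $(-a',-a')$.

For $g\geq2$, the components over $\Bbbk$ can be labelled as over $\C$ (Proposition~\ref{pr:types}). There is a hyperelliptic component $H$ if $\mu$ is hyperelliptic. There is a non-hyperelliptic component $W^1$, and a second one $W^2$ if $\mu$ is even; these two can be absent when $g\leq3$. For $\mu$ holomorphic and even, the complex components $W^1$ and $W^2$ have odd and even spin parity respectively. We write $[N]_p$ for the largest power of $p$ dividing $N$, and $[N]_0=1$.

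\begin{myth}\label{th:formula}
Let $p>0$ and $g\geq2$. Assume that $\mu$ is holomorphic or has a simple pole. Let $S^1$, $S^2$, $S^H$ be tautological expressions for the classes of the complex components. Then, over $\Bbbk$,
\[
[\overline H]=S^H,\qquad [\oW{}^2]=S^2-c_2S^H,\qquad
[\oW{}^1]=S^1-c_1S^H-\begin{cases}0&\text{if }p\neq2,\\ [\oW{}^2]&\text{if }p=2,\end{cases}
\]
where terms referring to absent components are omitted. For $\mu$ hyperelliptic, let $2a$ be the sum of the orders of the zeros and put $q=[a!]_p$.
\begin{itemize}
\item If $\mu$ is not even, then $c_1=q-1$.
\item If $\mu$ is even and $p\neq2$, then $c_i=q-1$ when the complex components $W^i$ and $H$ have the same parity, and $c_i=0$ otherwise.
\item If $\mu$ is even and $p=2$, these two values become $q/2-1$ and $q/2$.
\end{itemize}
\end{myth}

Our last result concerns the space of stable differentials.

\begin{myth}\label{th:cone}
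If $p>|Z|$, then $[\P\overline A_{g,Z,P}]=\Theta_{g,Z,P}$ over $\Bbbk$, for all $g$ and $P$. For every prime $p$, this equality fails for $g=1$ and $Z=P=(p)$.
\end{myth}

\begin{remark}
Two questions remain open when $0<p\leq|Z|$. We do not know whether $[\P\overline A_{g,Z,P}]$ is always tautological in $\P\oH_{g,n,P}$. And for meromorphic strata without a simple pole, our expression of $[\oW]$ contains boundary terms whose integer coefficients we do not compute (see Proposition~\ref{pr:sp}).
\end{remark}

\subsection{An example}\label{ssec:example}

Let $g=1$ and $\mu=(p,-p)$. The stratum is the $p$-torsion of the universal elliptic curve minus the zero section. Over $\C$ it has degree $p^2-1$ over $\M_{1,1}$. In characteristic $p$ the zero section has multiplicity $p$ in the $p$-torsion, and the stratum is reduced of degree $p^2-p$ (Lemma~\ref{lem:one}). Thus the complex stratum acquires a boundary component under reduction. This proves the last assertion of Theorem~\ref{th:cone}.

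A complex component can also acquire another component of the same stratum. For $g=4$, $\mu=(6)$ and $p=3$, the reduction of the even component contains the hyperelliptic one twice, and $[\oW{}^2]=S^2-2S^H$.

\subsection{Related work}

\subsubsection*{Classes over $\C$}
Faber and Pandharipande proved that hyperelliptic loci are tautological \cite{FabPan}. Holmes, Politopoulos and Sauvaget proved the same for the even and odd parts of strata, and showed how to compute their classes \cite{HPS}. We use these results and those of \cite{Sau}. For a fixed $\mu$, they extend by spreading out to all but finitely many primes. Our concern is with the remaining primes.

\subsubsection*{Strata in positive characteristic}
The complex components were classified by Kontsevich and Zorich \cite{KZ} and by Boissy \cite{Boi}; the question over other fields is raised in \cite{CY}. Grushevsky, Holmes and M\"oller construct a compactification that is smooth away from an explicit finite set of primes, and count the components in large characteristic \cite{GHM}. Hippold studies loci of exact differentials \cite{Hip}. To compute classes we need the components and their multiplicities for all $p$, and we prove what we need along the way.

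\subsubsection*{Methods}
The tangent space computation adapts \cite{Pol}. Twisted differentials and their dimension count come from \cite{FP}, and the conservation of residues is the source of the global residue condition of \cite{BCGGM}. Lemma~\ref{lem:psi} uses the splitting of $\psi$-classes of \cite{BSSZ,Sau,CSS}. Lemma~\ref{lem:moves} is an algebraic counterpart of the relations between handle bubblings in \cite{KZ,Boi}.

\subsection{Plan of the paper}

Section~\ref{sec:local} bounds the dimension of strata and of their boundary. In Section~\ref{sec:chains} we degenerate each component to a chain of elliptic curves from a short list. In Section~\ref{sec:mult} we study the stratum near these chains. This determines the reductions of the complex components, and gives Theorems~\ref{th:taut} and~\ref{th:formula} in Section~\ref{sec:classes}. Theorem~\ref{th:cone} is proved in Section~\ref{sec:cone}, which does not use Sections~\ref{sec:chains} and~\ref{sec:mult}.

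\section{Dimension of the strata and of their boundary}\label{sec:local}

Put $D=\sum m_ix_i$. Let $\delta=1$ if $\mu$ is holomorphic and $\delta=0$ otherwise, and put
\[
d=2g-3+n+\delta.
\]
If $p>0$, we denote by $\Car$ the Cartier operator. It is additive and satisfies $\Car(f^p\alpha)=f\,\Car\alpha$, $\Car(df)=0$ and $\Car(f^{p-1}df)=df$. If $p=0$, every elliptic curve counts as ordinary.

\subsection{Dimension of the strata}

\begin{mylem}\label{lem:eq}
Let $\pi$ be a family of stable curves of genus $g$, and let $L$ be a line bundle that is trivial on a fiber $X$. Near $X$, the locus where $L$ is trivial is defined by $g$ equations. If $L=\omega(-\mathcal E)$ for an effective Cartier divisor $\mathcal E$ not containing $X$, then $g-1$ equations suffice.
\end{mylem}

\begin{proof}
Locally $R\pi_*L$ is a complex $\O\to\O^g$, and the locus is the zero scheme of its differential. In the second case $R^1\pi_*L\to R^1\pi_*\omega=\O$ is surjective, because $H^0(\O_X)\to H^0(\O_X(\mathcal E))$ is injective. This gives a unimodular relation between the $g$ equations.
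\end{proof}

\begin{mypr}\label{pr:dim}\
\begin{enumerate}
\item The irreducible stable curves with $h$ nodes and $\omega\simeq\O(D)$ form a locus of dimension at most $d-h$.
\item The stack $\M_g(\mu)$ is flat over $\Z$, of pure relative dimension $d$.
\item If $p>0$, its tangent space has dimension $2g-3+n+h^0(\lfloor D/p\rfloor)$.
\end{enumerate}
\end{mypr}

\begin{proof}
Let $X$ be such a curve and $\alpha$ a differential with divisor $D$. The curves with the topological type of $X$ form a smooth stack of dimension $3g-3+n-h$. Its tangent space is $H^1(T_X(-\sum x_i))$. The dual is the space of quadratic differentials on the normalization with at most simple poles at the special points.

Let $E$ be a divisor supported on the markings, and $f\in H^0(\O_X(E))$. The obstruction to extending $f$ along a tangent vector $\theta$ is $\theta(f)\in H^1(\O_X(E))$. Its pairing with $\eta\in H^0(\omega(-E))$ is $\langle\theta,\eta\,df\rangle$. Likewise, the obstruction to extending $\alpha$ as a section of $\omega(-D)$ is $d(\iota_\theta\alpha)$. Its pairing with $f\in H^0(\O_X(D))$ is $-\langle\theta,\alpha\,df\rangle$.

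Suppose that $p>0$, and put $E_j=\lfloor D/p^j\rfloor$ and $V_j=H^0(\O_X(E_j))$. Then $\dim V_0=g$, and $\dim V_j=\delta$ for large $j$. The kernel of $d$ on $V_j$ consists of the $p$-th powers of the elements of $V_{j+1}$. For $X$ smooth, the tangent space of the stratum is the annihilator of $\alpha\,dV_0$. This gives (3).

Let $Y$ be a reduced component of the locus in (1), and take $X$ general in $Y$. The dimensions of the $V_j$ are locally constant on $Y$, so all their elements extend along $Y$. For $f\in V_j$ we have $f^{p^j-1}\alpha\in H^0(\omega(-E_j))$, since $D\geq p^jE_j$. Hence $\alpha f^{p^j-1}df$ is conormal to $Y$.

Choose $f_{j,k}\in V_j$ whose differentials form a basis of $dV_j$. The forms $f_{j,k}^{p^j-1}df_{j,k}$ are linearly independent. Indeed, if $j$ is the largest index in a relation, then applying $\Car^j$ gives a relation between the $df_{j,k}$. The number of these forms is $\sum_j(\dim V_j-\dim V_{j+1})=g-\delta$. This proves (1). For $p=0$ the space $\alpha\,dV_0$ already has dimension $g-\delta$.

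By Lemma~\ref{lem:eq} the stratum is locally defined by $g-\delta$ equations. By (1) its fibers over $\Z$ have codimension $g-\delta$. This gives (2).
\end{proof}

\subsection{Limits of differentials}\label{ssec:limits}

An \emph{arc} is a family over a complete discrete valuation ring, possibly of mixed characteristic, with valuation $\nu$ and uniformizer $\varpi$. We extend the ring whenever needed. Consider an arc of semi-stable curves with special fiber $X$ and smooth generic fiber. Let $\alpha\neq0$ be a differential on the generic fiber, none of whose zeros or poles specializes to a node.

Let $w(v)$ be the order of $\alpha$ along the irreducible component $X_v$, and let $\alpha_v$ be the restriction of $\varpi^{-w(v)}\alpha$ to $X_v$. Consider a node $xy=t$, where $x$ is a coordinate on $X_v$ and $y$ on $X_{v'}$. Since $\alpha$ has no zero or pole on the corresponding annulus, it is the product of a constant, a unit and $x^Idx/x$, for an integer $I$ called the \emph{twist}. Therefore
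\begin{equation}\label{eq:twist}
\operatorname{ord}\alpha_v=I-1,\qquad \operatorname{ord}\alpha_{v'}=-I-1,\qquad w(v')=w(v)+I\,\nu(t).
\end{equation}
At a self-node, $I=0$ and $\alpha_v$ generates the dualizing sheaf.

The coefficient of $dx/x$ in the Laurent expansion of $\alpha$ is the \emph{residue at the half-edge}. It changes sign if we use $y$. Its valuation is at least $\max(w(v),w(v'))$, and after division by $\varpi^{w(v)}$ it reduces to the residue of $\alpha_v$. These residues are \emph{conserved}: at each $v$, the residues at the half-edges and at the poles add up to zero. Indeed, modulo any power of $\varpi$, we can complete the open part of the family along $X_v$ to a smooth proper curve by attaching discs with the coordinates $x$. The form $\varpi^{-w(v)}\alpha$ is meromorphic on this curve, and the residue theorem applies.

If $\alpha$ has divisor $D$, we denote by $\mu_v$ the vector of orders of $\alpha_v$ at the markings and at the nodes joining $X_v$ to other components. Then $\alpha_v$ has no other zero or pole as a section of $\omega_{X_v}$.

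\begin{mycor}\label{cor:dim}
Let $B\subset\oM_{g,n}$ be closed and irreducible over $\Bbbk$, and contained in the closure of $\M_g(\mu)$, taken in equal or mixed characteristic. Choose an arc in $\M_g(\mu)$ tending to the generic curve of $B$. Let $h$ be the number of self-nodes of this curve and $k$ the number of meromorphic $\mu_v$. Then
\[
\dim B\leq 2g-2+n-h-k .
\]
If equality holds and $h=0$, then $B$ is the image under a gluing map of a product $\prod\oW_v$, where $W_v$ is a component of $\M_{g_v}(\mu_v)$.
\end{mycor}

\begin{proof}
Apply Proposition~\ref{pr:dim}(1) to each $X_v$, of arithmetic genus $g_v$, and use $\sum(2g_v-2+n_v)=2g-2+n$.
\end{proof}

\subsection{Genus one}

Let $g=1$, let $\mu$ be meromorphic, and put $N=\gcd(m_i)$. Consider configurations of $n$ points, not necessarily distinct, on an ordinary curve of genus one, such that $D\sim0$. The \emph{rotation number} of a configuration is $N/r$, where $r$ is the order of $D/N$ in the Jacobian.

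\begin{mylem}\label{lem:one}
The rotation number is locally constant. The configurations with rotation number $s$ form an irreducible locus, which has multiplicity $[s]_p$ in the scheme $\{D\sim0\}$.
\end{mylem}

\begin{proof}
Let $\mathcal E$ be the universal ordinary elliptic curve. The vector $\mu/N$ is primitive. So, after a change of basis, the map $D/N\colon\mathcal E^n/\mathcal E\to\mathcal E$ is the projection of $\mathcal E^{n-1}$ to a factor. It suffices to study $\mathcal E[N]$.

The order of a point is locally constant, because it can be read in the \'etale quotient. The locus of points of exact order $r$ is irreducible, by the irreducibility of modular and Igusa curves \cite[Chapters 10 and 12]{KM}. The scheme $\mathcal E[r]$ is smooth along this locus: for $r>1$ and $p>0$, apply Proposition~\ref{pr:dim}(3) to $(r,-r)$. Finally $\mathcal E[N]=[r]^{-1}\mathcal E[s]$, and the zero section has multiplicity $[s]_p$ in $\mathcal E[s]$.
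\end{proof}

We will use the following consequence. Let $b$ be the total order of the poles. Put all zeros at a point $x$ and all poles at a point $y$, where $x-y$ has order $b/\tau$. Then
\begin{equation}\label{eq:gcd}
\text{the configuration has rotation number }\gcd(\tau,N).
\end{equation}

\section{Degeneration to chains of elliptic curves}\label{sec:chains}

Until Section~\ref{ssec:hol}, the vector $\mu$ is meromorphic and $W$ is a component of $\M_g(\mu)$.

\subsection{Polar trees}

On a stable tree $\Gamma$, the vectors $\mu_v$ are determined by $\mu$. We call $\Gamma$ \emph{polar} if all of them are meromorphic. We say that $W$ \emph{reaches} a polar tree $\Gamma$ if $\oW$ contains a curve with dual graph $\Gamma$. We denote by $\zeta_\Gamma$ the gluing map.

\begin{mylem}\label{lem:tree}
Let $X\in\oW$ have a polar tree $\Gamma$ as dual graph, and let $\Gamma'$ be a contraction of $\Gamma$. Then $\Gamma'$ is polar, and there are components $W_v$ of the strata at its vertices such that $X\in\zeta_{\Gamma'}(\prod\oW_v)\subset\oW$.
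\end{mylem}

\begin{proof}
Take an arc in $W$ tending to $X$, and a subtree of $\Gamma$. The vertices of the subtree where $w$ is minimal span a forest. Let $v$ be a vertex of valence at most one in this forest. Along the edges of the subtree, $\alpha_v$ has at most one pole, which is simple. Since $\mu_v$ is meromorphic, the residue theorem gives a pole of $\alpha_v$ elsewhere. Hence every contraction of $\Gamma$ is polar.

A component of $\zeta_{\Gamma'}^{-1}(\oW)$ through $X$ has dimension at least $d-|E(\Gamma')|$. Its generic dual graph $\Gamma''$ lies between $\Gamma$ and $\Gamma'$, so its dimension is at most $d-|E(\Gamma'')|$ by Corollary~\ref{cor:dim}. Thus $\Gamma''=\Gamma'$, and we are in the case of equality.
\end{proof}

So the set of trees reached by $W$ is stable under contraction. It is also stable under the substitution, at a vertex $v$, of a tree reached by $W_v$.

\subsection{Chains}

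Let $g\geq1$, let $b$ be the total order of the poles, and put $b_i=b+2i-2$.

\begin{mydef}
The tree $\Gamma_\mu$ is a path of vertices $E_1,\dots,E_g$ of genus one, with two optional rational ends. The poles lie on a rational vertex attached to $E_1$, or on $E_1$ if there is only one pole. The zeros are placed in the same way at $E_g$. The vector of orders at $E_i$ is $(b_i,-b_i)$.

Let $\s=(s_1,\dots,s_g)$, where $s_i$ is a proper divisor of $b_i$. We denote by $\Ch(\s)$ the irreducible locus of curves with graph $\Gamma_\mu$ on which $E_i$ is ordinary with rotation number $s_i$. We say that $\s$ is a \emph{chain of} $W$ if $\Ch(\s)\subset\oW$.
\end{mydef}

By Lemmas~\ref{lem:one} and~\ref{lem:tree}, $W$ has a chain as soon as it reaches $\Gamma_\mu$. To produce degenerations we use a theorem of Keel \cite[Theorem 0.4]{Keel}: in every characteristic, $\psi_i$ is nef on $\oM_{g,n}$, and it is big on each closed subvariety that meets $\M_{g,n}$.

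\begin{mylem}\label{lem:psi}
Let $g\geq2$, let $x_i$ be a zero and $x_j$ a pole. Then $\oW$ contains a divisor of curves with two smooth components, of the following form. One component is rational, carries $x_i$, and has three special points. The other carries $x_j$, has nonnegative orders at the nodes, and varies in a whole component $W'$ of its stratum.
\end{mylem}

\begin{proof}
We pull back to a normal projective variety that is finite over $\oW$. The quotient of the leading coefficients of $\alpha$ at $x_i$ and $x_j$ is a rational section of a line bundle of class $(m_i+1)\psi_i-(m_j+1)\psi_j$. It is invertible over $W$. Its order along a boundary divisor $B$ is $w(v_i)-w(v_j)$, where $v_i$ and $v_j$ carry $x_i$ and $x_j$. Hence
\[
\big((m_i+1)\psi_i-(m_j+1)\psi_j\big)\psi_j^{d-1}=\sum_B\big(w(v_i)-w(v_j)\big)\,\psi_j^{d-1}\cdot B .
\]
The left side is positive, since $m_i+1>0\geq m_j+1$ and both classes are nef and big. So there is a divisor $B$ with $w(v_i)>w(v_j)$ and $\psi_j^{d-1}\cdot B>0$.

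The class $\psi_j$ comes from the moduli space at $v_j$. Therefore $X_{v_j}$ varies in a family of dimension $d-1$. The positive integers $2g_v-2+n_v$ add up to $d+1$. By Proposition~\ref{pr:dim}, the one at $v_j$ equals $d$, the curve $X_{v_j}$ is smooth, and it fills a component. The only other vertex is $v_i$, with $(g_v,n_v)=(0,3)$. The sign of the orders at the nodes follows from \eqref{eq:twist}.
\end{proof}

\begin{mypr}\label{pr:chain}
If $g\geq1$, then $W$ reaches $\Gamma_\mu$.
\end{mypr}

In particular, $W$ reaches the tree on which two given zeros, or two given poles, lie alone on a rational tail: degenerate the rational end of $\Gamma_\mu$ and contract.

\begin{proof}
Let $g=1$, and let $s$ be the rotation number of $W$. We have $s\neq b$, since otherwise a zero would coincide with a pole. By Lemma~\ref{lem:one} and \eqref{eq:gcd} with $\tau=s$, we can bring all zeros to a point $x$ and all poles to a point $y\neq x$. The limit has a polar tree, which contracts to $\Gamma_\mu$.

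Let $g\geq2$, and use induction on $2g-2+n$. Let $\Delta$ be the tree with a vertex of genus one carrying all zeros and a vertex of genus $g-1$ carrying all poles. It suffices to reach $\Delta$, because substituting chains at its two vertices gives $\Gamma_\mu$. We apply Lemma~\ref{lem:psi}.

\emph{The divisor has one node.} The rational component carries $x_i$ and another marking $x_l$. Substitute a chain at the other vertex and contract. We reach the two-vertex tree whose vertex of genus one carries all zeros and $x_l$. If $x_l$ is a zero, this is $\Delta$. Otherwise, substitute a chain at this vertex. This puts $x_l$ on a rational bridge, which we merge with the vertex of genus $g-1$.

\emph{The divisor has two nodes.} They are zeros for $W'$, so by induction they can be put alone on a rational tail. Hence $\oW$ contains a curve $Y\cup C'$. Here $Y$ is a cycle of two rational curves carrying $x_i$, and it is attached by a separating node to a smooth curve $C'$.

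The persistence of this node defines a divisor in $\oW$. Along it, $C'$ depends on at most $d-2$ parameters, so the side of genus one must vary. This side has orders $(m_i,-m_i)$ with $m_i\geq2$. It cannot remain a cycle of two curves, nor be irreducible and nodal, by Proposition~\ref{pr:dim}. So it is generically smooth. Substitute a chain for $C'$ and contract to obtain $\Delta$.
\end{proof}

\subsection{Changing the rotation numbers}

\begin{mylem}\label{lem:moves}
Let $g\geq2$ and let $\s$ be a chain of $W$. Put $(s,s')=(s_i,s_{i+1})$ and $c=b_i$. Each of the following moves gives a chain of $W$.
\begin{itemize}
\item[(A)] Let $0<I<c+2$ with $\gcd(I,c+2)=s'$. Let $\tau$ be a proper divisor of $c$ with $\gcd(\tau,I-1)=\gcd(s,I-1)$. Replace $(s,s')$ by $(\tau,\tau')$, for a suitable divisor $\tau'$ of $s'$.
\item[(B)] Let $0<I<c$ with $\gcd(I,c)=s$. Let $\tau'$ be a proper divisor of $c+2$ with $\gcd(\tau',I+1)=\gcd(s',I+1)$. Replace $(s,s')$ by $(\tau,\tau')$, for a suitable divisor $\tau$ of $s$.
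\item[(C)] Replace $s_g$ by its gcd with the orders of all zeros, or $s_1$ by its gcd with the orders of all poles.
\end{itemize}
\end{mylem}

\begin{proof}
For (C), contract the edge to the rational end and degenerate again, using \eqref{eq:gcd}.

For (A) and (B), contract the edge between $E_i$ and $E_{i+1}$. By Lemma~\ref{lem:tree} we may assume that $g=2$ and $\mu=(m_1,m_2)$, where $m_1=c+2$ in case (A) and $m_1=-c$ in case (B). Thus $d=3$. Let $\epsilon$ be the sign of $m_1$. Let $\sigma_1,\sigma_2$ be the rotation numbers of the curves carrying $x_1,x_2$. Let $\tau_2$ be the number prescribed by the move for the second curve.

Let $Y$ be a cycle of two rational curves, one carrying $x_1$ and the other attached to a smooth curve $E$ of genus one carrying $x_2$. Let $t_1,t_2$ be the smoothing parameters of the nodes of $Y$, and $t$ that of the separating node.

\emph{Step 1. At each point of the normalization of $\oW$ over such a curve, $t_1^{I_1}/t_2^{I_2}$ is a unit for some positive integers with $I_1+I_2=|m_1|$.} Along an arc in $W$ tending to this point, \eqref{eq:twist} gives such integers with $I_1\nu(t_1)=I_2\nu(t_2)$. So $\nu(t_1)/\nu(t_2)$ takes finitely many values.

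Let $f=t_1^k/t_2^l$ with $k,l>0$. By Zariski's main theorem, either $f$ is a morphism to $\P^1$ near our point, or the closure of its graph contains the whole fiber $\P^1$. In the second case $\nu(f)$ is zero on some arcs and positive on others. Hence $f$ is a morphism whenever $l/k$ is not one of the finitely many values, and then $\nu(f)$ has the same sign on all arcs. It follows that only one value occurs. For this value $\nu(f)$ is always zero, so $f$ is a unit.

The locus $t_1=t_2=t=0$ in $\oW$ has dimension at most one. By Step 1, $t$ does not vanish identically on any component of $\{t_1=0\}=\{t_2=0\}$. Similarly, $t_1t_2$ does not vanish identically on any component of $\{t=0\}$.

\emph{Step 2.} On the Tate curve $\mathbb G_m/\varpi^{|m_1|\Z}$, the point $\varpi^I$ has order $|m_1|/\sigma_1$. Attach this curve to a general $E$ with rotation number $\sigma_2$. We get an arc in $\Ch(\s)$ tending to $Y\cup E$, on which $t_1,t_2$ have valuations $|m_1|-I$ and $I$. Lift it to the normalization. At its limit we have $(I_1,I_2)=(I,|m_1|-I)$.

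Let $B$ be a prime divisor of the normalization through this point on which $t_1=0$. Its general curve is a rational curve carrying $x_1$, attached at two points to a smooth curve of genus one. By \eqref{eq:twist}, the latter lies in $\M_1(\epsilon I_1-1,\epsilon I_2-1,m_2)$. As $\dim B=2$, it fills a component. The gcd of the orders is $N=\gcd(I-\epsilon,m_2)$, and by \eqref{eq:gcd} this component has rotation number $\gcd(\sigma_2,N)=\gcd(\tau_2,N)$.

\emph{Step 3.} By Lemma~\ref{lem:one}, $B$ also has a point over $Y\cup E'$, where $E'$ is general with rotation number $\tau_2$. The pair $\{I_1,I_2\}$ is the same there, since it is determined by the orders of $t_1$ and $t_2$ along $B$. A component of $\{t=0\}$ through this point is a chain of $W$, with rotation numbers $\tau_1$ and $\tau_2$.

Along an arc in this chain tending to our point, the first curve is a Tate curve and $I_1\nu(t_1)=I_2\nu(t_2)$. The difference of its two special points has order $|m_1|/\gcd(I_1,I_2)=|m_1|/\sigma_1$ in the group of components. Its order $|m_1|/\tau_1$ is a multiple of this number, so $\tau_1$ divides $\sigma_1$.
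\end{proof}

\begin{mydef}
The \emph{type} of $W$ is its smallest chain in the lexicographic order. For $g\geq2$, the \emph{standard} sequences are
\[
\s^1=(1,\dots,1),\qquad \s^2=(1,\dots,1,2),\qquad \s^H=(b_1/2,\dots,b_g/2),
\]
where $\s^2$ is included only if $\mu$ is even, and $\s^H$ only if $\mu$ is hyperelliptic. For $g=1$, they are the $(s)$ with $s\mid\gcd(m_i)$ and $s\neq b$.
\end{mydef}

\begin{mypr}\label{pr:standard}
The type of $W$ is standard.
\end{mypr}

\begin{proof}
For $g=1$ the type is the rotation number, by \eqref{eq:gcd}. Let $g\geq2$. We use an elementary fact.

\smallskip
$(*)$ \emph{Let $r,\sigma\geq3$. If every $u$ prime to $r$ with $0<u<r$ is congruent to $1$ modulo $\sigma$, then $(r,\sigma)=(6,4)$.}
\smallskip

To see this, take $u=2$ if $r$ is odd, and $u=r/2\pm1$ if $4\mid r$. If $r\equiv2$ modulo $4$, take $u=r/2+2$ and $u=r/2+4$ when $r\geq10$, and $u=5$ when $r=6$.

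Let $(s,s')$ be consecutive entries of the type, and put $r=c/s$ and $r'=(c+2)/s'$. By minimality, (A) gives $s\mid us'-1$ for all $0<u<r'$ prime to $r'$. Likewise (B) gives $s'\mid us+1$ for all $0<u<r$ prime to $r$. Taking $u=1$, we get $s'=1$ or $s'=s+1$. In particular $s$ and $s'$ are coprime, and the congruences in $(*)$ hold for $(r',s)$ and for $(r,s')$.

If $s'=1$, then $s\leq2$, since $(r',s)=(6,4)$ would give $s=c$. If $s'=s+1\geq3$, then $r=2$. Indeed $(r,s')=(6,4)$ would give $(r',s)=(5,3)$, contradicting $(*)$. The pair $(2,1)$ is not minimal: move (B) with $I=2$ turns it into $(1,2)$ or $(2,2)$, and move (A) with $I=2$ turns $(2,2)$ into a pair beginning with $1$.

So every pair is $(1,1)$, $(1,2)$ or $(c/2,c/2+1)$. If $s_i\geq2$ for some $i<g$, then the pair starting at $i$ is of the third kind. So are the pairs following it. So are the pairs preceding it, because $(1,2)$ is of the third kind when $c=2$. Hence the type is $(1,\dots,1)$, $(1,\dots,1,2)$ or $(b_1/2,\dots,b_g/2)$.

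By (C), $s_g$ divides the orders of all zeros and $s_1$ divides the orders of all poles. In the last case this says that $\mu$ is hyperelliptic. In the second case the zeros have even orders. It remains to exclude that $b\geq4$ and some pole has odd order.

For $c\geq4$ even, move (A) with $I=2$ turns $(1,2)$ into $(2,1)$ or $(2,2)$. Move (B) with $I=2$ turns $(2,2)$ into $(2,1)$ or $(1,1)$. So we can move the entry $2$ to the left until it disappears or arrives at $E_1$, where (C) removes it. Then $\s^1$ is a chain of $W$, a contradiction.
\end{proof}

\subsection{Holomorphic strata}\label{ssec:hol}

Let $\mu$ be holomorphic and let $W$ be a component. For a boundary divisor of $\oW$, Corollary~\ref{cor:dim} gives $h+k\leq1$. So there are two kinds of boundary divisors.
\begin{enumerate}
\item[(i)] The general curve is irreducible with one node. The divisor is obtained from a component of $\M_{g-1}(\mu,-1,-1)$ by gluing the two poles.
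\item[(ii)] The general curve is reducible without self-nodes, and exactly one $\mu_v$ is meromorphic. The divisor is the image of a product $\prod\oW_v$. No $\mu_v$ has a simple pole, since a node of twist zero would join two meromorphic vertices.
\end{enumerate}

\begin{mylem}\label{lem:hor}
The closure $\oW$ contains a divisor of kind \textup{(i)}.
\end{mylem}

\begin{proof}
It suffices to find a curve with a self-node in $\oW$, because the persistence of this node then defines a divisor. This is clear for $g=1$. Let $g\geq2$, and use induction on $2g-2+n$. The class $\psi_1^g$ vanishes on $\M_{g,1}$ over $\C$ \cite{Loo}. By specialization and pull-back it vanishes on $\M_{g,n}$ over $\Bbbk$. As $d\geq g$, Keel's theorem shows that $W$ is not complete. So $\oW$ has a boundary divisor. If it is of kind (ii), apply the induction hypothesis at a holomorphic vertex.
\end{proof}

For $g\geq2$, we define $\Ch(\s)$ and the standard sequences as those of $(\mu,-1,-1)$ in genus $g-1$, with the two poles glued. The rational end becomes a nodal cubic $E_0$. Chains and types are defined as before.

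By Lemma~\ref{lem:hor}, $W$ has a chain. Every chain of $W$ lies in a divisor of kind (i), so the type of $W$ is standard. In both the holomorphic and the meromorphic case, the sequences have length $\ell=g-\delta$.

\section{Neighborhood of the standard chains}\label{sec:mult}

In this section $\ell\geq1$ and the stratum is nonempty. Let $X$ be a general curve of $\Ch(\s)$, and work on a chart of $\oM_{g,n}$ at $X$. For a separating node $e$, let $T_e$ be the Cartier divisor of the universal curve formed by the side that carries the zeros. Let $I_e+1$ be the order of the pole on that side. The line bundle
\[
L=\omega\Big(-D-\sum I_eT_e\Big)
\]
is trivial on $X$. Let $\D$ be the scheme where it is trivial. It coincides with $\M_g(\mu)$ away from the boundary, and it is defined by $\ell$ equations by Lemma~\ref{lem:eq}.

The intersection of $\D$ with the boundary stratum of $X$ is, as a scheme, the product of the strata at the vertices. It has codimension $\ell$ in that boundary stratum, and multiplicity $\prod[s_i]_p$ along $\Ch(\s)$ by Lemma~\ref{lem:one}. Hence $\D$ is a complete intersection, and the smoothing parameters of the nodes form a regular sequence on it. In particular no component of $\D$ lies in the boundary, and
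\begin{equation}\label{eq:mult}
\sum_W\operatorname{mult}(W)\,e(W,\s)=\prod_{i=1}^\ell[s_i]_p .
\end{equation}
The sum is over the components having the chain $\s$. Here $\operatorname{mult}(W)$ is the multiplicity of $W$ in $\M_g(\mu)$, and $e(W,\s)\geq1$ is the intersection multiplicity of $\oW$ with the boundary stratum along $\Ch(\s)$.

\subsection{The hyperelliptic chain}

\begin{mylem}\label{lem:hyp}
Let $g\geq2$ and let $\mu$ be hyperelliptic. Exactly one component $H$ has the chain $\s^H$, and $e(H,\s^H)=1$. This component consists of hyperelliptic curves and has no other chain.
\end{mylem}

\begin{proof}
Write $D=aF-a'G$, with $F$ and $G$ effective of degree two. Then $a=b_\ell/2$, and $a'=b_1/2$ if $\mu$ is meromorphic. If $\mu$ is holomorphic, put $a'=0$ and $G=y+y'$. Here $y,y'$ are auxiliary sections through smooth points of $E_0$ whose sum is equivalent to twice the attaching point. On the formal neighborhood of $X$, put
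\[
M=\O\Big(F-G+2\sum T_e\Big).
\]
The two special points of each $E_i$, $i\geq1$, differ by a point of order two. So $M$ is trivial on $X$.

The Jacobian of $X$ is the product of those of the $E_i$. Choose coordinates $z_i$ on the formal relative Jacobian that restrict to coordinates on these factors. In the holomorphic case we adjust $y'$, by Hensel's lemma, so that $z_0(M)=0$. The locus $S$ where $M$ is trivial is then defined by $\ell$ equations. Its intersection with the boundary stratum lies in the locus where all the differences are killed by $2$, which is smooth of codimension $\ell$ by Lemma~\ref{lem:one}. So $S$ is smooth of dimension $d$ and transverse to the boundary stratum. The first assertion will follow if every arc in $\M_g(\mu)$ tending to $X$ lies in $S$.

Suppose that $M$ is not trivial on such an arc. Choose $i\geq1$ with $\nu(z_i(M))$ minimal, and put $c=b_i/2$. Multiplication by $p$ is the composition of Frobenius and Verschiebung. The linear part of the Verschiebung is diagonal and invertible modulo $\varpi$, since the $E_i$ are ordinary. Hence the $i$-th coordinate of $M^{-c}$ also has minimal and finite valuation, say $k$. Thus $M^{-c}$ is trivial modulo $\varpi^k$. Modulo $\varpi^{k+1}$ it is given by a class $\gamma\in H^1(\O_X)$ whose component on $E_i$ is nonzero.

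On the arc $L$ is trivial, so
\[
\omega\otimes M^{-c}\simeq\O\Big((a-c)F+(c-a')G+\sum(I_e-2c)T_e\Big).
\]
The coefficient $I_e-2c$ is positive for the nodes between $E_i$ and the zeros, and negative for the other separating nodes. For the latter, $-T_e$ is linearly equivalent to the complementary side. So the right side is the bundle of an effective divisor that contains all components of $X$ except $E_i$. Therefore $\omega\otimes M^{-c}$ has a section whose restriction to $X$ is a nonzero holomorphic differential $\omega_i$ supported on $E_i$.

Modulo $\varpi^k$ this is a section of $\omega$. It extends modulo $\varpi^{k+1}$ as a section of $\omega\otimes M^{-c}$. It also extends as a section of $\omega$, since the Hodge bundle commutes with base change. The difference of the two obstructions is $\gamma\cup\omega_i\in H^1(\omega_X)$, which is nonzero. This is a contradiction.

Thus $F\sim G$ on $H$, and the curves are hyperelliptic. After forgetting the markings of order zero, the involution extends to any chain of $H$. It acts by $-1$ on the Jacobian and fixes the two special points of each $E_i$, $i\geq1$. So these points differ by a point of order two, and the chain is $\s^H$.
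\end{proof}

\subsection{Characteristic two}

\begin{mylem}\label{lem:two}
Let $p=2$ and $\ell\geq2$, and let $\mu$ be even. Exactly one component $W$ has the chain $\s^2$. It has multiplicity two, and $e(W,\s^2)=1$.
\end{mylem}

\begin{proof}
The right side of \eqref{eq:mult} is $2$, so it suffices to show that every such $W$ has multiplicity at least two. Put $E=\lfloor D/2\rfloor$. By Proposition~\ref{pr:dim}(3), we must show that $h^0(E)>\delta$ at the generic point of $W$. Both $\alpha$ and $\Car\alpha$ are sections of $\omega(-E)$.

Take an arc from the generic point of $W$ to that of $\Ch(\s^2)$. Expanding $\alpha$ at a smooth point of $X_v$, we see that if $\Car\alpha_v\neq0$, then $\Car\alpha$ has order $w(v)/2$ along $X_v$. This applies to $E_\ell$, where $\alpha_v$ is a square times the holomorphic differential of an ordinary curve. So $\Car\alpha\neq0$. If $\mu$ is meromorphic with even poles, then $h^0(E)=h^0(\omega(-E))\geq1$ and we are done.

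In the other cases the end of the chain opposite to the zeros has simple poles, so $\Car\alpha_v\neq0$ there as well. The value of $w$ at this end differs from its value at $E_\ell$. Hence $\Car\alpha/\alpha$ has different orders along these two components, and is not constant. So $h^0(\omega(-E))\geq2$, and Riemann--Roch gives $h^0(E)>\delta$.
\end{proof}

\subsection{Components and types}

\begin{mypr}\label{pr:types}
Each standard sequence $\s$ is a chain of exactly one component $W$. This component has type $\s$, and $e(W,\s)=1$. Thus the type is a bijection from the components to the standard sequences.
\end{mypr}

\begin{proof}
For $g=1$, use Lemma~\ref{lem:one}, \eqref{eq:gcd} and \eqref{eq:mult}. Let $g\geq2$. Existence, uniqueness and $e=1$ follow from \eqref{eq:mult} and Lemmas~\ref{lem:hyp} and~\ref{lem:two}. It remains to see that no component has both chains $\s^1$ and $\s^2$. For $p=2$, it would have multiplicities one and two at once.

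For $p=0$ we use the spin parity, after gluing the two simple poles if there are any. It is constant in families of stable spin curves \cite{Cor}. The limit spin structure on $E_i$ is $b_i/2$ times the difference of the special points, and it has a section exactly when $s_i$ is even. So, up to a constant depending only on $\mu$,
\begin{equation}\label{eq:parity}
\text{the parity of a component with chain $\s$ is }\#\{i: s_i\text{ is even}\}\bmod 2 .
\end{equation}

For $p$ odd, such a component would lie in the reductions of the two distinct components of types $\s^1$ and $\s^2$ in characteristic zero. By flatness its multiplicity would be at least two, contradicting \eqref{eq:mult}.
\end{proof}

The components $W^1$ and $W^2$ of the introduction are those of types $\s^1$ and $\s^2$, when these sequences differ from $\s^H$.

\section{Computation of classes of strata}\label{sec:classes}

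\subsection{Characteristic zero}

We use three results on Chow classes over $\C$.
\begin{itemize}
\item The closure of $\M_g(\mu)$ is tautological \cite[Theorem 3]{Sau}.
\item The closures of loci of hyperelliptic curves with marked Weierstrass points, conjugate pairs and free points are tautological \cite{FabPan}.
\item If all $m_i$ are even, the difference of the closures of the even and odd parts of $\M_g(\mu)$ is tautological \cite[Theorem 1.1]{HPS}.
\end{itemize}
All these cycles are defined over $\overline\Q$. So the same holds over any algebraically closed field of characteristic zero.

\begin{mypr}\label{pr:zero}
Theorem~\ref{th:taut} holds for $p=0$.
\end{mypr}

\begin{proof}
If $\ell=0$, the stratum is $\M_{g,n}$. For $g=1$ and $\mu$ meromorphic, $\M_1(\mu/s)$ is the union of the components of $\M_1(\mu)$ whose rotation number is a multiple of $s$. We conclude by M\"obius inversion. For $g\geq2$, the three results above separate the components, except when $\mu=(\mu',-1,-1)$ with $\mu'$ holomorphic and even.

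In that case let $W'$ be the component of $\M_{g+1}(\mu')$ with the same type as $W$. Let $\zeta$ be the map gluing the two poles. The class $\zeta^*[\oW{}']$ is tautological \cite[Appendix A]{GP}. It is a combination, with positive coefficients, of the components of $\zeta^{-1}(\oW{}')$. By Lemma~\ref{lem:hor} and Proposition~\ref{pr:types}, exactly one of them meets $\M_{g,n}$, namely $\oW$. The others lie over divisors of kind (ii). They are images of products of components without simple poles, so they are tautological.
\end{proof}

\subsection{Reduction of a component}

Let $p>0$. Choose a discrete valuation ring of characteristic zero with residue field $\Bbbk$, large enough that the components and rational equivalences under consideration are defined over its fraction field. The specialization map $\operatorname{sp}$ sends the class of a subvariety to the class of the special fiber of its closure. It commutes with proper push-forwards, Chern classes and Gysin maps \cite[Section 20.3]{Ful}. So it preserves tautological expressions. We denote Euler's function by $\varphi$.

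\begin{mypr}\label{pr:sp}
Let $\ell\geq1$ and let $W_0$ be a component in characteristic zero. Then
\begin{equation}\label{eq:sp}
\operatorname{sp}[\oW_0]=\sum_Wc(W_0,W)\,[\oW]+\sum_Bc_B\,[B],
\qquad c(W_0,W)=\sum_{\s'}\prod_{i=1}^\ell\varphi(s_i/s_i').
\end{equation}
Here $W$ runs over the components over $\Bbbk$, and $\s$ is its type. The sequence $\s'$ runs over the chains of $W_0$ such that each $s_i/s'_i$ lies in $\{1,p,p^2,\dots\}$. The $c_B$ are positive integers, and each $B$ is the image of a product $\prod\oW_v$ with at least two factors. The sum over $B$ is empty if $\mu$ is holomorphic or has a simple pole.
\end{mypr}

\begin{proof}
The special fiber of the closure of $W_0$ has pure dimension $d$. Its components that meet $\M_{g,n}$ are among the $\oW$. Let $B$ be a component in the boundary. Corollary~\ref{cor:dim} gives $h+k\leq1-\delta$. If $\mu$ is holomorphic, this is impossible for a singular curve. Otherwise $h=0$ and $k=1$, and $B$ is a product as stated.

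Suppose that $\mu$ has a simple pole $y$. It lies on the meromorphic vertex $v_0$ of $B$. Let $v$ be another vertex, and let $q_1,\dots,q_j$ be its nodes, which all lead to $v_0$. By conservation of residues at $v$, the residues of $\alpha_{v_0}$ at $q_1,\dots,q_j$ add up to zero on all of $W_{v_0}$. This is absurd if $y$ and $q_1$ are the only poles at $v_0$. Otherwise, degenerate $W_{v_0}$ so that $y$ and $q_1$ lie alone on a rational tail, using Proposition~\ref{pr:chain} in positive genus. By \eqref{eq:twist}, $w$ is smaller on the tail than on the rest of the curve. The limit differential on the tail has a nonzero residue at $y$, hence at $q_1$. So the residue at $q_1$ has smaller valuation than those at $q_2,\dots,q_j$, and the sum is not zero. Hence there is no such $B$.

To compute $c(W_0,W)$, intersect with the boundary stratum of the chains near a general point of $\Ch(\s)$. By Proposition~\ref{pr:types}, $\oW$ is the only component of $\D$ there, and $e(W,\s)=1$. In characteristic zero all the numbers $e(W_0,\s')$ equal one, by \eqref{eq:mult}. So $c(W_0,W)$ is the coefficient of $\Ch(\s)$ in the reduction of the sum of the chains of $W_0$.

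We compute it on each factor $\M_1(b_i,-b_i)$. Let $\gamma(s',s)$ be the coefficient of the component with rotation number $s$ in the reduction of the one with rotation number $s'$. It vanishes unless $s/s'$ is a power of $p$. If $p^k\mid s$, we apply flatness and Lemma~\ref{lem:one} to the points killed by $p^kb_i/s$. This gives $\sum_{j=0}^k\gamma(s/p^j,s)=p^k$, so $\gamma(s/p^k,s)=\varphi(p^k)$.
\end{proof}

\subsection{Proof of Theorems~\ref{th:taut} and~\ref{th:formula}}

\begin{proof}[Proof of Theorem~\ref{th:taut}]
We may assume that $p>0$ and $\ell\geq1$, and we use induction on $2g-2+n$. In \eqref{eq:sp}, the left side is tautological by Proposition~\ref{pr:zero}, and the classes $[B]$ are tautological by induction.

The components $W_0$ and $W$ are indexed by the same set of standard sequences. If $\s'$ contributes to $c(W_0,W)$, then $\operatorname{type}(W_0)\leq\s'\leq\operatorname{type}(W)$ in the lexicographic order. So the matrix $c(W_0,W)$ is triangular, with ones on the diagonal. Inverting it shows that every $[\oW]$ is tautological.
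\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:formula}]
There are no boundary terms in \eqref{eq:sp}, so it remains to compute the off-diagonal coefficients. Those of $[\oW{}^1]$ vanish. Those of $[\oW{}^2]$ vanish for $p\neq2$. For $p=2$, the chain $\s'=\s^1$ contributes $\varphi(2)=1$ to the reduction of the complex component $W^1$.

If $\mu$ is hyperelliptic, our assumption gives $b_1=2$ and $\s^H=(1,2,\dots,a)$. The weights $\prod\varphi(s_i/s_i')$ of all sequences $\s'$ allowed for $\s=\s^H$ add up to $[a!]_p=q$. The sequence $\s'=\s^H$ has weight one and belongs to the complex hyperelliptic component. Each other sequence belongs to exactly one non-hyperelliptic component. If $\mu$ is not even, this gives $c_1=q-1$.

If $\mu$ is even, the component is determined by \eqref{eq:parity}. For $p$ odd, all the $\s'$ have the parity of $\s^H$. For $p=2$ and $a\geq2$, exchanging the values $s_2'=1$ and $s_2'=2$ preserves the weight and changes the parity. So each parity has total weight $q/2$. This gives the stated values of $c_1$ and $c_2$.
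\end{proof}

\section{Classes in the space of stable differentials}\label{sec:cone}

\subsection{Zeros of small order}

Let $D$ be any divisor supported on the $n$ markings of a smooth curve of genus $g$. We allow $(g,n)=(0,2)$. Let $\A(D)$ be the stack of pointed curves with a nonzero section of $\omega(-D)$. Let $\mathfrak R(D)$ be the space of vectors with sum zero indexed by the negative coefficients of $D$. Put $\delta(D)=1$ if $D\geq0$, put $\delta(D)=0$ otherwise, and let
\[
\chi(D)=4g-4+n-\deg D .
\]

\begin{mylem}\label{lem:smooth}
If all coefficients of $D$ are less than $p$, then $\A(D)$ is smooth over $\Z_{(p)}$ of relative dimension $\chi(D)+\delta(D)$. The residue map $\A(D)\to\mathfrak R(D)$ is also smooth.
\end{mylem}

\begin{proof}
Write $D=\sum k_ix_i-\sum\beta_jy_j$. On the total space of $\pi_*\omega(\sum\beta_jy_j)$, consider the first $k_i$ coefficients of the differential at each $x_i$, together with the residues. We show that their derivative is surjective at each point $(C,\alpha)$ of $\A(D)$.

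A linear form on the target is
\[
\eta\longmapsto\sum\res_{x_i}(f_i\eta)+\sum c_j\res_{y_j}\eta,
\]
where $f_i$ is a principal part of order at most $k_i$. Suppose that it kills the image. It then kills $H^0(\omega(\sum\beta_jy_j))$. By Serre duality there is a function $f$ with principal parts $f_i$ and no other poles, such that $f-c_j$ vanishes to order $\beta_j$ at $y_j$.

Now take the Schiffer variation $\theta=z^{-1}\partial_z$ at a general point $z_0$. The variation of $\alpha$ has polar part $\pm d(\iota_\theta\alpha)$ at $z_0$. By the residue theorem, the linear form takes the value $\pm\res_{z_0}\big((\iota_\theta\alpha)\,df\big)$ on it. Hence $df=0$. The poles of $f$ have order less than $p$, so $f$ is constant and the linear form is zero.
\end{proof}

\subsection{Proof of Theorem~\ref{th:cone}}

The last assertion was proved in Section~\ref{ssec:example}. Assume that $p>|Z|$. Put $D=\sum k_ix_i-\sum\beta_jy_j$, $\chi=\chi(D)$ and $\delta=\delta(D)$.

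The locus $A_{g,Z,P}$ is open in $\A(D)$, and it is dense in each fiber. Indeed, its complement is a union of loci $\A(D')$ with $D'>D$ and $\delta(D')=\delta$. Marking the remaining zeros and applying Proposition~\ref{pr:dim} gives $\dim\A(D')\leq\chi(D')+\delta<\chi+\delta$.

The space $\P\oH_{g,n,P}$ is flat over $\Z$ with integral fibers, so specialization preserves $\Theta_{g,Z,P}$. The special fiber of the closure of $\P A_{g,Z,P}$ has pure dimension $\chi+\delta-1$. By Lemma~\ref{lem:smooth}, it contains each component of $\P\overline A_{g,Z,P}$ over $\Bbbk$ once. We must show that it has no other component. Suppose that $B$ is one, and take an arc in $A_{g,Z,P}$ whose projectivization tends to the generic point of $B$. We will show that $\dim B\leq\chi+\delta-2$.

\subsubsection*{The limit point}
Start from the stable model of the arc. Insert minimal chains of rational curves at the nodes and at the poles of order at least two, so that no zero of $\alpha$ specializes to one of these points. Let $X$ be the new special fiber. Each inserted component has two special points, and $\alpha_v$ has a zero elsewhere on it. Normalize $\alpha$ by $\min w=0$. We claim that the limit point is determined by the stable limit curve and by the $\alpha_v$ with $w(v)=0$.

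This is clear for the section of $\omega(\sum\beta_jy_j)$ on the stable model. Let $z$ be a coordinate at a pole of order $\beta\geq2$ on the stable model. Let $z'=z/\tau$ be a coordinate on the component $X_v$ that carries this pole, and write $\alpha=\sum_{k\geq0}c_kz'^{\,k+1-\beta}dz'/z'$. Then $\nu(c_0)=w(v)\leq\nu(c_k)$. If $u'^{\,\beta-1}=c_0$, the coordinates in \eqref{eq:polar} are
\[
u=\tau u',\qquad a_k=u'^{\,k}c_k/c_0 .
\]
They tend to zero if $w(v)>0$, and their limits are determined by $\alpha_v$ otherwise.

It remains to see that the limit is not in the zero section of the cone. This is clear if $w$ vanishes on a component of the stable model. Otherwise $w$ vanishes on an inserted component that carries a pole, because $w$ is concave along the inserted chains. On this component $\nu(c_k)>0$ for $k\geq\beta-1$. As $\alpha_v$ has a zero away from the special points, some $a_k$ is a unit. This proves the claim. It also shows that $X$ is singular, since otherwise $B$ would be a component of $\P\overline A_{g,Z,P}$.

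\subsubsection*{Cutting the graph}
From now on the vertices are the components of the normalization of $X$. Orient each edge so that its twist $I_e$ is nonnegative. Let $w_0$ be the smallest value of $w$ at the source of an edge with $I_e>|Z|$. Let $U$ be the set of vertices with $w\leq w_0$; it consists of all vertices if there is no such edge. We call \emph{cut edges} the edges leaving $U$.

Put $I'_e=\min(I_e,|Z|+1)$. Then $I'_e=I_e$ for the edges inside $U$. For $v\in U$, define $D_v$ by the coefficients of $D$ at the markings, by $I_e'-1$ at the source of each edge, and by $-I'_e-1$ at its target. All these coefficients are at most $|Z|<p$, and $(X_v,\alpha_v)\in\A(D_v)$. Define $D_c$ by the same rule on each connected component $c$ of the rest of the curve, viewed as a single vertex of arithmetic genus $g_c$ with $n_c$ special points. Then
\[
\sum_{v\in U}\chi(D_v)+\sum_c\chi(D_c)=\chi .
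\]

\subsubsection*{The vertices in $U$}
Let $E_U$ and $m_U$ be the numbers of edges and of marked poles in $U$. Let $h$ be the number of these edges with twist zero, and $\lambda$ the number of values of $w$ on $U$. Let $k_U$ be the number of connected components of $U$, and $\delta_U$ the number of those without a marked pole.

Consider the space $\mathcal F$ of conserved systems of residues on the edges and poles of $U$. It has dimension $E_U+m_U-|U|+\delta_U$. It is the kernel of an incidence matrix, so its Pl\"ucker coordinates are $0$ or $\pm1$. The residues of $\alpha$ at the cut edges have valuation greater than $w_0$. So, after corrections of valuation greater than $w_0$ along a spanning forest and at the poles, the residues of $\alpha$ give a point of $\mathcal F$.

Divide each coordinate by $\varpi^{w(v)}$, where $v$ carries the pole or is the target of the edge, and reduce modulo $\varpi$. The residues of the $\alpha_v$ then lie in the limit $\Lambda$ of the rescaled space $\mathcal F$. The Pl\"ucker vector of $\Lambda$ is an initial form of that of $\mathcal F$. So $\Lambda$ is defined over $\mathbb F_p$, and it is graded by the values of $w$.

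The space $\bigoplus_{v\in U}\mathfrak R(D_v)$ has dimension $E_U+h+m_U-|U|+\sum\delta(D_v)$. By Lemma~\ref{lem:smooth}, the preimage of $\Lambda$ in $\prod\A(D_v)$ has dimension at most $\sum\chi(D_v)+\delta_U-h$. Rescaling the differentials separately for each value of $w$ preserves this preimage and does not change the limit point. This action has finite stabilizers, since on each inserted component $\alpha_v$ has a zero away from the special points. So $U$ contributes at most $\sum\chi(D_v)+\delta_U-h-\lambda$ to $\dim B$.

If $U$ contains all vertices, then $\delta_U=\delta$. Moreover $h+\lambda\geq2$, because $X$ is singular. So $\dim B\leq\chi+\delta-2$.

\subsubsection*{The other vertices}
Otherwise each $c$ contributes at most $3g_c-3+n_c+\epsilon_c$, where $\epsilon_c=1$ if $(g_c,n_c)=(0,2)$ and $\epsilon_c=0$ otherwise. This number is $\chi(D_c)-\Delta_c$, with
\[
\Delta_c=g_c+(e_c-1)+\Big(\sum_eI'_e+|P_c|-\epsilon_c\Big)-|Z_c| .
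\]
Here the sum runs over the $e_c$ cut edges ending on $c$, and $|P_c|$ and $|Z_c|$ are the total orders of the marked poles and zeros on $c$.

Since $X$ is connected, $\sum_c(e_c-1)\geq k_U-1$. If $\epsilon_c=1$, then $c$ has two cut edges or a pole of order at least two. So the large parenthesis is always at least $\max I'_e$, and it is larger if $c$ carries a pole. Some cut edge has $I'_e=|Z|+1$. Hence $\sum\Delta_c\geq k_U$, with strict inequality if a pole lies outside $U$. On the other hand $k_U\geq\delta_U$, with strict inequality if a pole lies in $U$. In all cases $\sum\Delta_c\geq\delta_U+1-\delta$. As $\lambda\geq1$, we obtain
\[
\dim B\leq\chi+\delta_U-h-\lambda-\sum_c\Delta_c\leq\chi+\delta-2 .
\]
This contradiction proves the theorem. \qed

\begin{thebibliography}{99}

\bibitem{BCGGM} M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky, M. M\"oller, \emph{Compactification of strata of Abelian differentials}, Duke Math. J. 167 (2018).

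\bibitem{Boi} C. Boissy, \emph{Connected components of the strata of the moduli space of meromorphic differentials}, Comment. Math. Helv. 90 (2015).

\bibitem{BSSZ} A. Buryak, S. Shadrin, L. Spitz, D. Zvonkine, \emph{Integrals of $\psi$-classes over double ramification cycles}, Amer. J. Math. 137 (2015).

\bibitem{CY} D. Chen, F. Yu, \emph{An algebro-geometric perspective on the topology of moduli spaces of differentials}, arXiv:2601.13127.

\bibitem{Cor} M. Cornalba, \emph{Moduli of curves and theta-characteristics}, in Lectures on Riemann surfaces, World Scientific, 1989.

\bibitem{CSS} M. Costantini, A. Sauvaget, J. Schmitt, \emph{Integrals of $\psi$-classes on twisted double ramification cycles and spaces of differentials}, arXiv:2112.04238.

\bibitem{FabPan} C. Faber, R. Pandharipande, \emph{Relative maps and tautological classes}, J. Eur. Math. Soc. 7 (2005).

\bibitem{FP} G. Farkas, R. Pandharipande, \emph{The moduli space of twisted canonical divisors}, J. Inst. Math. Jussieu 17 (2018).

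\bibitem{Ful} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{GP} T. Graber, R. Pandharipande, \emph{Constructions of nontautological classes on moduli spaces of curves}, Michigan Math. J. 51 (2003).

\bibitem{GHM} S. Grushevsky, D. Holmes, M. M\"oller, \emph{The irreducible components of strata of curves with a differential in positive characteristic}, arXiv:2612.42758.

\bibitem{Hip} M. Hippold, \emph{The moduli space of twisted exact differential forms on curves in positive characteristic}, arXiv:2606.19241.

\bibitem{HPS} D. Holmes, G. Politopoulos, A. Sauvaget, \emph{DR cycles and strata of differentials with spin parity}, arXiv:2509.03650.

\bibitem{KM} N. Katz, B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton University Press, 1985.

\bibitem{Keel} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).

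\bibitem{KZ} M. Kontsevich, A. Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. 153 (2003).

\bibitem{Loo} E. Looijenga, \emph{On the tautological ring of $\M_g$}, Invent. Math. 121 (1995).

\bibitem{Pol} A. Polishchuk, \emph{Moduli spaces of curves with effective $r$-spin structures}, Contemp. Math. 403 (2006).

\bibitem{Sau} A. Sauvaget, \emph{Cohomology classes of strata of differentials}, Geom. Topol. 23 (2019), 1085--1171.

\end{thebibliography}

\end{document}
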